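\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Harmonic measure rigidity]{Harmonic measure rigidity for quarter-pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed manifold of strictly $1/4$-pinched negative curvature the harmonic measure at infinity is singular to the visual measure and to the Patterson--Sullivan measure, unless the curvature is constant. This settles Sullivan's conjecture for such manifolds in every dimension. Equivalence of the measures would force the associated periodic cycle functionals to match. We rule this out by counting the independent terms in their expansions at a closed geodesic, using a version of the matching functions technique for jets of stable manifolds. The argument also applies to finitely supported random walks.
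\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a closed connected $C^\infty$ manifold of dimension $d+1\ge2$ with a metric of negative curvature. Denote by $X$ its universal cover and by $\Gamma$ the deck group. Recall that a base point $o\in X$ determines three measures on the ideal boundary $\partial X$. The {\it visual measure} is the image of the round measure on the unit sphere at $o$. The {\it Patterson--Sullivan measure} comes from the measure of maximal entropy of the geodesic flow. The {\it harmonic measure} is the law of the limit point of Brownian motion started at $o$.

The three measures coincide if $N$ is locally symmetric, and they are expected to be mutually singular otherwise; see the survey~\cite{LS}. For the visual and Patterson--Sullivan measures this is Katok's entropy conjecture. It was proved near real and complex hyperbolic metrics by Humbert~\cite{Hu}, and a proof in general is announced in~\cite{OAI}. For the visual and harmonic measures it is known as {\it Sullivan's conjecture}~\cite{Su}.

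Both statements about the harmonic measure hold for surfaces, by work of Katok~\cite{Kat} and Ledrappier~\cite{L} which relies on conformal invariance. In higher dimensions local symmetry is known under the much stronger assumption that the measures are equal at every base point~\cite{L,Y,FL,BFL,BCG}. We only assume that they are not singular. Call $N$ {\it strictly $1/4$-pinched} if, after rescaling, its sectional curvatures lie in $(-4,-1]$.

\begin{theorem}\label{thm_main}
Let $N$ be strictly $1/4$-pinched. Then exactly one of the following holds:
\begin{enumerate}
\item $N$ has constant curvature;
\item the harmonic measure is singular to the visual measure and to the Patterson--Sullivan measure.
\end{enumerate}
\end{theorem}

The entropy of Brownian motion is at most the product of its drift and the volume entropy. Equality holds precisely when the harmonic and Patterson--Sullivan measures are equivalent~\cite{L,LS}. Hence, among strictly $1/4$-pinched metrics, equality characterizes constant curvature. For random walks the exceptional case disappears.

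\begin{theorem}\label{thm_walk}
Let $N$ be strictly $1/4$-pinched. Consider a random walk on $\Gamma$ whose step distribution has finite support which generates $\Gamma$ as a semigroup. Then its hitting measure on $\partial X$ is singular to the visual measure and to the Patterson--Sullivan measure.
\end{theorem}

\begin{remark}
In constant curvature Theorem~\ref{thm_walk} is a case of the singularity conjecture of Kaimanovich and Le Prince~\cite{KLP}; see~\cite{KT} for earlier work on cocompact groups. This special case does not need Section~4, and no priority is claimed for it.
\end{remark}

\begin{remark}
We do not prove Sullivan's conjecture without pinching. The assumption is used to obtain affine structures on horospheres and a $C^1$ Anosov splitting, and again to bound volume growth.
\end{remark}

The proofs build on the matching functions technique of Gogolev and Rodriguez Hertz~\cite{GRH}. They use temporal distances as a source of matching relations and collect all such relations on unstable leaves. Then semicontinuity, minimality and holonomy invariance turn the differentials of these relations into an invariant subbundle, which is the obstruction to smoothness. Here the temporal distance, or its analogue for the unstable Jacobian, is matched with the cross ratio of the Green function. We expand both at a closed geodesic. Roughly speaking, the Green function has $o(w^{2d})$ independent terms of order at most $w$. The subbundle argument, applied to relations among the jets of stable leaves, shows that the geometric side has at least $cw^{2d}$ such terms unless the stable foliation is smooth.

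Several other ideas are borrowed. The upper bound adapts the dimension counts of Colding--Minicozzi~\cite{CM} and Li~\cite{Li}. The parallel transport is Kanai's~\cite{Kan}, and the dichotomy in Lemma~\ref{lemma_parallel} is modelled on the classical distinction between linear Lie algebras with and without rank one elements. Expansions at a periodic orbit were used for entropy rigidity of $3$-dimensional flows in~\cite{DLVY,Go}. Nothing from~\cite{OAI} is used, and we have not compared its methods with those of Section~4.

\subsection{Organization}
Section~2 collects background, establishes the matching of cross ratios and sets up expansions at a periodic orbit. In Section~3 we prove both theorems, assuming a proposition on independence of jets. That proposition is proved in Section~4.

\section{Preliminaries}

\subsection{Regularity of the horospherical foliations}

From now on the curvature lies in $[-a^2,-1]$ with $1\le a<2$. Let $\phi^t$ be the geodesic flow on the unit tangent bundle $M$ of $N$. Denote by $W^s,W^u$ its strong foliations, by $E^s,E^u$ their tangent bundles, and by $W^{0s},W^{0u}$ the weak foliations, which are minimal. Up to a constant factor, $D\phi^t|_{E^u}$ and $D\phi^{-t}|_{E^s}$ expand at rates between $e^t$ and $e^{at}$. We use the following facts.

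\begin{enumerate}
\item[(F1)] The bundles $E^s,E^u$, and hence the local holonomies, are uniformly $C^{1+\vartheta}$ for some $\vartheta>0$~\cite{Ha}.
\item[(F2)] Each strong leaf has a smooth affine structure isomorphic to $\R^d$. These structures vary continuously in the $C^\infty$ topology and the flow acts by affine maps (Sadovskaya and Kalinin--Sadovskaya; see~\cite[Theorem 2.1]{Kal}).
\item[(F3)] A function which is uniformly $C^\infty$ along $W^u$ and along $W^{0s}$ is $C^\infty$~\cite{J}.
\item[(F4)] If $E^s$ is $C^\infty$ then $N$ is locally symmetric~\cite{Gh,BFL,BCG}, and so, by pinching, has constant curvature. The flip $v\mapsto-v$ gives the same for $E^u$.
\end{enumerate}

The space of oriented geodesics of $X$ carries a symplectic form $\omega$, and the strong leaves project to transverse Lagrangian submanifolds. We view flow invariant objects on this space when convenient. The form $\omega$ identifies $E^u$ with the dual of $E^s$. Hence (F2) gives a {\it parallel transport} of $E^u$ along both strong foliations.

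\begin{lemma}\label{lemma_hol}
Parallel transport of $E^u$ along $W^s$ is the derivative of the weak stable holonomy.
\end{lemma}

\begin{proof}
Let $g(z,z')\in GL(E^u(z))$, $z'\in W^s(z)$, be the ratio of the two maps. By (F1) and (F2), $g(z,z')=I+O(\mathrm{dist}(z,z'))$. Both maps commute with the flow, so $g(z,z')=D\phi^{-t}g(\phi^tz,\phi^tz')D\phi^t=I+O(e^{(a-2)t})$. Let $t\to\infty$.
\end{proof}

\subsection{Boundary kernels and the matching relation}

Let $Y=X$ for Brownian motion and $Y=\Gamma o$ for a random walk. Denote by $G$ the Green function and by $\nu$ the hitting measure. The following facts are standard; see~\cite{AS,An,An2,Gou}.

The measure $\nu$ is ergodic and has no atoms. The Martin kernels $\cM_x$, $x\in\partial X$, are positive harmonic functions on $Y$ with $\cM_x(o)=1$, and the hitting measure from $z$ is $\cM_x(z)\,d\nu(x)$. The {\it Na\"im kernel}
$$
\Theta(x,y)=\lim_{z\to y}\frac{\cM_x(z)}{G(z,o)}
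$$
exists locally uniformly in $x\ne y$, and it is continuous and positive. In particular, $\cM_x(z)\to0$ as $z\to y\neq x$, and the Dirichlet problem at infinity is solvable.

Let $\sigma$ be the visual or the Patterson--Sullivan measure. The Liouville or Bowen--Margulis measure, respectively, is ergodic and corresponds to a $\Gamma$-invariant measure $K(x,y)\,d\sigma(x)\,d\sigma(y)$. Here $x$ and $y$ are the forward and backward endpoints, and the {\it geometric kernel} $K$ is continuous and positive. We write $K_1\sim K_2$ if locally $K_1(x,y)=c_1(x)c_2(y)K_2(x,y)$ with $c_1,c_2$ continuous and positive. Equivalently, $K_1$ and $K_2$ have the same cross ratio
$$
\frac{K_i(x,y)K_i(x',y')}{K_i(x,y')K_i(x',y)}.
$$
For $K$ the logarithm of the cross ratio is a periodic cycle functional. In the Patterson--Sullivan case it is a non-zero constant multiple of the temporal distance~\cite{Ot}.

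\begin{lemma}\label{lemma_match}
If $\nu$ is not singular to $\sigma$ then $\Theta\sim K$.
\end{lemma}

\begin{proof}
By ergodicity $\nu=\psi\sigma$ with $\psi>0$. The families of measures $\Theta(\cdot,y)\nu$ and $K(\cdot,y)\sigma$ are $\Gamma$-equivariant up to scalars. Hence, if $R(x,y)=\psi(x)\Theta(x,y)/K(x,y)$, the ratio $R(x,y)/R(x',y)$ is $\Gamma$-invariant.

We now apply the usual Liv\v sic argument. Fix a bounded fundamental domain $\mathcal D$ in the unit tangent bundle of $X$. Choose a compact set $L\subset\partial X$ on which $\psi$ is continuous and positive. Let $L'\subset M$ be the set of vectors all of whose lifts within distance $1$ of $\mathcal D$ point to $L$. By Lusin's theorem we may assume that $L'$ has measure greater than $1/2$.

For almost every $(x,x',y)$ the geodesics $(x,y)$ and $(x',y)$ are backward asymptotic and, by the ergodic theorem, visit $L'$ simultaneously at times $t_i\to-\infty$. This gives $g_i\in\Gamma$ such that $g_ix,g_ix'\in L$ approach each other and stay away from $g_iy$. Thus $R(x,y)=R(x',y)$. So the cross ratios agree almost everywhere, and by continuity everywhere.
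\end{proof}

\subsection{Jets of stable leaves}\label{sec_jets}

An {\it adapted chart} is a Darboux chart $(\xi,\eta)$ on the space of geodesics in which a given local unstable leaf is $\{\eta=0\}$. A Lagrangian germ at $(x,0)$ transverse to this leaf is a graph $\xi=s(\eta)$, where $s=\nabla S$ and $S(0)=0$. We equip it with a density $\rho(\eta)|d\eta|$, taken up to a scalar and normalized by $\rho(0)=1$. The {\it jet} of this pair consists of the blocks
$$
s^{(i)}=D^is(0)\in S^{i+1}\R^d,\qquad \rho^{(i)}=D^i\rho(0)\in S^i\R^d,\qquad i\ge1.
$$
We give the entries of the $i$-th blocks {\it degree} $i$. A polynomial in the jet has {\it type I} if it does not involve the $\rho$-blocks, and {\it type II} if it is affine in them.

A change of adapted chart has the form $(\xi'(\xi,\eta),C(\xi,\eta)\eta)$ with $C$ a matrix. List the $s$-blocks first and the $\rho$-blocks second, each in increasing order. By the chain rule every block transforms as a tensor, plus a polynomial in the preceding blocks with coefficients smooth in $x$. This rule does not raise the degree and it preserves both types. Hence polynomials of degree at most $D$ and of a given type form a vector bundle over $M$, on which the flow acts. The bundle and the action are uniformly smooth along $W^u$. Ordering multidegrees lexicographically gives an invariant filtration whose quotients are tensor bundles of $E^u$.

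The stable leaf of $z$ with its parallel density defines the {\it stable jet} at $z$, which depends continuously on $z$. In an adapted chart we write $s_x,S_x,\rho_x$ for the stable leaf through $(x,0)$. By Lemma~\ref{lemma_hol},
\begin{equation}\label{eq_parallel}
\text{the forms }\partial_{x_i}s_x(\eta)\cdot d\eta\text{ are parallel, and so }\rho_x=\det\partial_xs_x .
\end{equation}

\subsection{Expansions at a periodic orbit}

Let $p$ be a point of period $\ell$, let $f$ be the Poincar\'e map and let $A=D\phi^\ell|_{E^u(p)}$. Write the moduli of the eigenvalues of $A$ as $\mu^{w_i}$, where $1=w_1\le\dots\le w_d\le a$. Use a basis compatible with the corresponding spectral subspaces, and put $\Lambda=\mathrm{diag}(\mu^{w_i},\mu^{-w_i})$.

Birkhoff normalization and Borel's lemma give a Darboux chart at $p$ in which the Taylor series of $f$ commutes with $\Lambda$. This series preserves both axes and, since $a<2$, is linear on them. After symplectic corrections infinitely tangent to the identity (shears and cotangent lifts), the axes are $W^u_{loc}(p)$ and $W^s_{loc}(p)$ with their affine coordinates $x$ and $y$. We always use such a chart. Note that $x$ and $y$ also parametrize the forward and backward endpoints.

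Let $J(x)$ consist of $x$ and the stable jet at $(x,0)$, so that $J(0)=0$. Fix a small closed convex neighborhood $B_0$ of $0$ with $A^{-1}B_0\subset B_0$ and put $B_n=A^{-n}B_0$.

Let $\cP$ be the ring of polynomials in $x$ and the jet variables. We grade it by {\it weight}: the coefficient of $\eta^\beta$ in $S$ or in $\rho$ has weight $\sum\beta_iw_i$. Thus $x_i$ has weight $w_i$, the weights in $s^{(i)}$ lie in $[i+1,2i+2)$, and those in $\rho^{(i)}$ lie in $[i,2i)$. Define the ideal
$$
I(p)=\{P\in\cP:\ \sup\nolimits_{B_n}|P\circ J|=O(\mu^{-kn})\text{ for all }k\}.
$$
Reversing time gives the unstable leaves $\eta=u_y(\xi)=\nabla S'_y(\xi)$ through $(0,y)$, and the objects $\rho'_y$, $J'$, $B'_n$, $I'(p)$.

Let $T$ denote composition with the action of $f^{-1}$ on jets over $W^u(p)$. For $P\in\cP$ of weight $w$ the normal form gives $TP=T_0P+T_1P$, where $T_0P\in\cP$ has weight $w$ and the coefficients of $T_1P$ are flat at $x=0$. By triangularity, the eigenvalues of $T_0$ on the finite dimensional space of weight $w$ have modulus $\mu^{-w}$.

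\begin{lemma}\label{lemma_exp}
\begin{enumerate}
\item There is a linear map $P\mapsto\hat P$ from $\cP$ to polynomials in the jet with smooth coefficients on $W^u(p)$, such that $T\hat P=\widehat{T_0P}$ and $\hat P-P$ is flat at $x=0$. It preserves types and degree bounds. If $P$ has weight $w$ then $|P\circ J|\le\mu^{-wn+o(n)}$ on $B_n$.
\item If $P\circ J=O(\mu^{-kn})$ on $B_n$ then every homogeneous part $P_w$ with $w<k$ satisfies $\hat P_w\circ J=0$ and belongs to $I(p)$. In particular $I(p)$ is graded.
\item Let $\delta$ be a linear functional on $\cP$ which vanishes on $I(p)$ and on all weights $\ge w$. For each $k$ there are signed measures $\theta_n$ on $B_n$, of total variation $O(\mu^{wn})$, such that $\int\hat P\circ J\,d\theta_n=\delta P$ for all $P$ with weights $\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\hat P=P+\sum_{j\ge0}T^jT_1T_0^{-j-1}P$. By flatness the terms decay superexponentially in every $C^r$ norm on $B_0$, and their sum is flat. The identity $T\hat P=\widehat{T_0P}$ follows from the formula and extends $\hat P$ to the whole leaf.

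Stable jets are invariant. So the functions $\hat P\circ J$ with $P$ of weight $w$ form a finite dimensional subspace of $C(B_0)$, on which $Tg=g\circ A^{-1}$ has eigenvalues of modulus $\mu^{-w}$. Since $\sup_{B_n}|g|=\sup_{B_0}|T^ng|$, we obtain (1) and (2).

By (2), $\delta$ descends to the space of functions $\hat P\circ J$ with weights $\le k$. There $\delta\circ T^{-n}$ has norm $O(\mu^{wn})$. Represent it by a measure on $B_0$ using the Hahn--Banach theorem, and push this measure forward by $A^{-n}$.
\end{proof}

In particular, if $P$ ranges over a bounded set of polynomials with weights $\le k$, then
\begin{equation}\label{eq_test}
\sup\nolimits_{B_n}|P\circ J|\le C\mu^{-kn}\quad\Longrightarrow\quad|\delta P|\le C'\mu^{(w-k)n}.
\end{equation}

We will repeatedly use the following procedure, which we call {\it truncation}. For $x\in B_n$ and $y\in B_n'$ the graphs of $s_x$ and $u_y$ meet within $\mu^{-n+o(n)}$ of the origin. Replace $s_x,\rho_x,u_y,\rho'_y$ by their Taylor polynomials of high degree. By the implicit function theorem, the intersection point and finitely many derivatives at this point become smooth functions of finitely many entries of $J(x)$ and $J'(y)$. The error is $O(\mu^{-kn})$ with $k$ as large as we wish. By Lemma~\ref{lemma_exp}(1), replacing a smooth function of $J$ or $J'$ by the part of its Taylor series with weights $\le k$ causes an error of the same size.

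\section{Proof of Theorems~\ref{thm_main} and~\ref{thm_walk} on singularity of harmonic measures}

Fix a periodic point $p$ and a lift of it. For a kernel $K$ and an integer $q\ge1$ define
$$
\chi_q(K)=\liminf_{n\to\infty}-\frac1n\log\sup\big\{|\det(K(x_i,y_j))_{i,j\le q}|:\ x_i\in B_n,\ y_j\in B_n'\big\}.
$$
If $K_1\sim K_2$ then $\chi_q(K_1)=\chi_q(K_2)$. The theorems follow from two opposite estimates.

\begin{proposition}\label{prop_upper}
Let $\kappa>\max\{d,ad-1\}$ for Brownian motion and $\kappa>ad-1$ for a random walk. Then there is $c>0$ such that $\chi_q(\Theta)\ge cq^{1+1/\kappa}$ for all large $q$.
\end{proposition}

\begin{proposition}\label{prop_lower}
Let $K$ be either geometric kernel. Put $d_*=d$ if the curvature is constant and $d_*=2d$ otherwise. Then there is $C$ such that $\chi_q(K)\le Cq^{1+1/d_*}$ for infinitely many $q$.
\end{proposition}

Indeed, if the curvature is not constant we can choose $\kappa<2d$. For a random walk in constant curvature we take $a=1$ and $\kappa<d$. In both situations $\chi_q(\Theta)>\chi_q(K)$ for some $q$, so $\nu$ is singular to $\sigma$ by Lemma~\ref{lemma_match}. For Brownian motion in constant curvature the three measures coincide. It remains to prove the propositions.

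\begin{proof}[Proof of Proposition~\ref{prop_upper}]
Let $\gamma\in\Gamma$ be the translation by $\ell$ along the lifted geodesic of $p$. For $z\in X$ let $r(z)$ be the distance to this axis and let $\tau(z)\in\R$ be the position of the nearest point on it. By comparison, $|\nabla\tau|\le1/\cosh r$ and $(\sinh r)''\ge\sinh r$ along geodesics. The function $\tau$ extends continuously to $\partial X$ with values in $[-\infty,\infty]$. We have $B_n=\gamma^nB_0$, and we may assume that $\tau\ge1$ on $B_0$ and $\tau\le-1$ on $B_0'$.

Put $H_t=Y\cap\{\tau\le t\}$ and $\|u\|_t=\sup_{H_t}|u|$. Let $Z_t$ be $\{\tau=t\}$ for Brownian motion. For a random walk let it be the set of points of $H_t$ from which one step can leave $H_t$. Below $u$ is a linear combination of the $\cM_x$, $x\in B_n$, and all levels lie in $[0,n\ell]$. Then $u$ tends to zero at infinity in $H_t$, so the maximum principle holds on $H_t$ with boundary $Z_t$.

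\smallskip
{\it Step 1: the two ends.} The kernels $\cM_x$, $x\in B_0$, are uniformly bounded on $H_0$. By equivariance and the Harnack inequality,
\begin{equation}\label{eq_top}
\|\cM_x\|_{n\ell}\le Ce^{C_1n},\qquad x\in B_n.
\end{equation}
Let $v$ be the harmonic extension of a continuous function $\psi\ge0$ on $\partial X$ which equals $1$ where $\tau\ge0$ and $0$ where $\tau\le-1/2$. Then $v$ is bounded below on $Z_0$, so $|u|\le C\|u\|_0\,v$ on $H_0$. Divide by $G(z,o)$ and let $z\to y\in B_0'$. For $u=\sum c_i\cM_{x_i}$ we get
\begin{equation}\label{eq_bottom}
\Big|\sum c_i\Theta(x_i,y)\Big|\le C\|u\|_0\int\Theta(x,y)\psi(x)\,d\nu(x)\le C'\|u\|_0 .
\end{equation}

{\it Step 2: points far from the axis.} We claim that there is a constant $R$ such that, for all $\eps\in(0,1]$,
\begin{equation}\label{eq_far}
z\in H_t,\quad r(z)\ge\log(1/\eps)+R\quad\Longrightarrow\quad|u(z)|\le\tfrac1{16}\|u\|_{t+\eps}.
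\end{equation}
If $r$ has minimum $r_0$ on a geodesic segment, the comparison inequalities show that $\tau$ varies along it by at most $\pi/\sinh r_0$. Hence every segment from $z$ to $\{\tau\ge t+\eps\}$ meets the convex tube $\{\sinh r\le\pi/\eps\}$, whose distance from $z$ is at least $R-C$. So, for large $R$, the set $Z_{t+\eps}$ is far from $z$ and subtends a small angle at $z$.

Move $z$ into a fixed compact fundamental domain. As $\nu$ has no atoms, every point of $\partial X$ has a neighborhood in $X\cup\partial X$ on which some positive harmonic function $v$ is at least $1$, while $v\le1/16$ on the fundamental domain. By compactness, if $R$ is large then the translate of $Z_{t+\eps}$ lies in one of these neighborhoods. The maximum principle gives \eqref{eq_far}.

\smallskip
{\it Step 3: points near the axis.} Let $Z_t^*=Z_t\cap\{r\le\log(1/\eps)+R\}$. We find finite sets $E_t\subset Z_t^*$ such that
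\begin{equation}\label{eq_gain}
u|_{E_t}=0\quad\Longrightarrow\quad\|u\|_t\le\tfrac1{16}\|u\|_{t+\eps},
\end{equation}
and $\#E_t\le b(t)$ for an $\ell$-periodic function $b$ with $\int_0^\ell b\le C\eps^{-\kappa}$. We use that a ball of radius $j$ has volume at most $Ce^{adj}$. The sums below run over the integers $0\le j\le\log(1/\eps)+R+2$.

For a random walk take $E_t=Z_t^*$ and $b(t)=\#E_t$. A point $z$ belongs to $Z_t$ for a set of $t$ of length at most $Ce^{-r(z)}$. Hence $\int_0^\ell b\le C\sum_je^{(ad-1)j}\le C\eps^{-\kappa}$.

For Brownian motion put $r_*(z)=c\eps e^{r(z)}$. For small $c$ and $z\in Z_t^*$ we have $r_*(z)\le1$, and the ball of radius $r_*(z)$ about $z$ lies in $\{|\tau-t|\le\eps\}$. On the ball of half this radius $|\nabla u|\le C\|u\|_{t+\eps}/r_*(z)$. Let $E_t\subset Z^*_t$ be a maximal set for which the balls of radii $c'r_*(z)$ are disjoint. If $c'$ is a small enough constant, the gradient bound and \eqref{eq_far} give \eqref{eq_gain}. Moreover, $\#E_t$ is at most
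$$
b(t)=C\int_{\{|\tau-t|\le\eps,\ r\le\log(1/\eps)+R+1\}}(\eps e^r)^{-d-1}\,d\vol,
$$
and $\int_0^\ell b\le C\eps^{-d}\sum_je^{(ad-d-1)j}\le C\eps^{-\kappa}$.

\smallskip
{\it Step 4: volumes.} Let $\eps=\ell/l$, where $l=\lfloor cq^{1/\kappa}\rfloor$ and $c$ is small. By averaging, there is $t_0\in[0,\eps)$ such that $b(t)\le q/2$ for at least half of the levels $t=t_0+j\eps$ in each period. Call these levels good.

Take $x_i\in B_n$ and $y_j\in B_n'$ with $\det\Theta(x_i,y_j)\neq0$, and let
$$
\cB_t=\Big\{c\in\R^q:\ \Big\|\sum c_i\cM_{x_i}\Big\|_t\le1\Big\}.
$$
These symmetric convex sets decrease with $t$, and they are bounded by \eqref{eq_bottom}. Let $t$ be good and write $\cB=\cB_{t+\eps}$. By \eqref{eq_gain} there is a subspace $L$ of dimension at least $q/2$ such that $\cB_t\supset\frac12\big(\cB+16(\cB\cap L)\big)$. Among the sections of $\cB$ parallel to $L$ the central one has the largest volume. So Fubini's theorem gives
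$$
\vol\cB_t\ge2^{-q}16^{q/2}\vol\cB=2^q\vol\cB_{t+\eps}.
$$
Together with \eqref{eq_top} this yields $\vol\cB_0\ge c_q2^{ql(n-1)/2}e^{-C_1qn}$. On the other hand, $|\det\Theta(x_i,y_j)|\vol\cB_0\le C^q$ by \eqref{eq_bottom}. Hence $\chi_q(\Theta)\ge q(\frac l2\log2-C_1)$.
\end{proof}

The second estimate rests on the following statement, which is proved in Section~4.

\begin{proposition}\label{prop_indep}
If the curvature is not constant then, for every periodic point $p$, the ideals $I(p)$ and $I'(p)$ contain no non-zero polynomial of type I or II.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop_lower}]
Suppose that $\theta_{i,n}$ and $\theta'_{j,n}$, $i,j\le q$, are signed measures on $B_n$ and $B_n'$ of total variation $O(\mu^{wn})$, and that the matrices $\big(\iint K\,d\theta_{i,n}\,d\theta'_{j,n}\big)$ converge to an invertible matrix. The determinant of such a matrix is the integral of $\det K(x_i,y_j)$ against the product of all $2q$ measures. Hence $\chi_q(K)\le2wq\log\mu$. So it suffices to find such measures, for every $m$, with $q\ge cm^{d_*}$ and $w\le Cm$. We may replace $K$ by an equivalent kernel.

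\smallskip
{\it Constant curvature.} After linear changes of $x$ and $y$,
$$
K\sim(1-2x\cdot y+|x|^2|y|^2)^{-d}=|y|^{-2d}\,\big|x-y/|y|^2\big|^{-2d}.
$$
The Taylor series consists of terms of bidegree $(j,j)$, and each of them is a non-degenerate pairing. Otherwise a non-zero constant coefficient operator would annihilate $|x|^{-2d}$ away from $0$. This is impossible: modulo polynomials, the Fourier transform of a regularization of $|x|^{-2d}$ is a non-zero multiple of $|\zeta|^d$ for odd $d$ and of $|\zeta|^d\log|\zeta|$ for even $d$. We take for $\theta_{i,n},\theta'_{j,n}$ finite differences with step $c\mu^{-n}$ which approximate the derivatives at $0$ of order at most $m$.

\smallskip
Now assume that the curvature is not constant. Truncation expands each of the two kernels below into a formal series in $J$ and $J'$. We will find $m^{2d}$ functionals $\delta_i$, and as many $\delta'_j$, as in Lemma~\ref{lemma_exp}(3) with $w\le Cm$, such that the values of $\delta_i\otimes\delta'_j$ on this series form an invertible matrix. That lemma, with $k>2w$, then supplies the measures.

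\smallskip
{\it The Patterson--Sullivan kernel.} Let $(\xi,\eta)$ be the intersection point of the graphs of $s_x$ and $u_y$. By Stokes' theorem the temporal distance is, up to sign, the symplectic area
$$
\Delta(x,y)=S_x(\eta)+S'_y(\xi)-\xi\cdot\eta .
$$
Thus $K\sim e^{h\Delta}$ with $h\neq0$. Restrict the formal series to the jets with $s^{(1)}=\mathrm{diag}(v_i)$, $u^{(1)}=\mathrm{diag}(v'_i)$ and all higher blocks zero. It becomes a product of $d$ factors, each of the form
\begin{multline*}
\exp\Big(h\,\frac{xy+\frac12v'x^2+\frac12vy^2}{1-vv'}\Big)\\
=\sum_{j,k\ge0}(-1)^j\binom{1/2}{j}\frac{h^k}{k!}\;v^jH_k(x,v)\;v'^jH_k(y,v').
\end{multline*}
Here $H_k(x,v)=\exp(\frac v{2h}\partial_x^2)x^k$, and the identity is Mehler's formula multiplied by $(1-vv')^{1/2}$. No coefficient vanishes, and the products $\prod_iv_i^{j_i}H_{k_i}(x_i,v_i)$ form a homogeneous basis of $\R[x_1,\dots,x_d,v_1,\dots,v_d]$.

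Restricting a type I polynomial and taking its coordinate in this basis, with all $j_i,k_i<m$, defines $m^{2d}$ homogeneous functionals. By Proposition~\ref{prop_indep} they extend to homogeneous functionals on $\cP/I(p)$. Do the same for $J'$. The resulting matrix is diagonal and invertible.

\smallskip
{\it The visual kernel.} Here $K$ is equivalent to the Jacobian of $(x,y)\mapsto(\xi,\eta)$. By \eqref{eq_parallel},
$$
K\sim\frac{\rho_x(\eta)\rho'_y(\xi)}{\det(I-Du_y(\xi)Ds_x(\eta))}.
$$
Recall the Lagrange--Good formula~\cite{Good}, in which square brackets denote Taylor coefficients. If $g$ and $\psi$ are holomorphic near a closed polydisc centered at $0$, and $g$ maps it into its interior with fixed point $z_*$, then $\sum_\alpha[z^\alpha](\psi g^\alpha)=\psi(z_*)/\det(I-Dg(z_*))$. Apply this to the truncated map $g(\xi,\eta)=(s(\eta),u(\xi))$. The formal series of $K$ is then
$$
\sum_{\alpha,\beta}c_{\alpha\beta}\,c'_{\alpha\beta},\qquad c_{\alpha\beta}=[\eta^\beta](s^\alpha\rho),\quad c'_{\alpha\beta}=[\xi^\alpha](u^\beta\rho').
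$$
The polynomial $c_{\alpha\beta}$ has type II and weight $\sum(\alpha_i+\beta_i)w_i$. These polynomials are linearly independent, since they reduce to $x^\alpha[\eta^\beta]\rho$ when the $s$-blocks vanish. By Proposition~\ref{prop_indep} they remain independent modulo $I(p)$. The same applies to the $c'_{\alpha\beta}$. Homogeneous dual functionals, with all $\alpha_i,\beta_i<m$, give the identity matrix.
\end{proof}

\section{Proof of Proposition~\ref{prop_indep} on independence of jets}

By (F4) neither $E^s$ nor $E^u$ is smooth, and by symmetry it is enough to consider $I(p)$. We run the argument twice. In the first run the polynomials have type I and the $s$-blocks are called {\it active}. In the second run they have type II and the $\rho$-blocks are active. In the second run we may use the result for type I, in both time directions. A monomial of the current type is {\it inert} unless it is a single active variable.

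We need two lemmas, whose proofs come at the end of the section. Let $\cE$ be the bundle of polynomials of the current type and of degree at most $D$.

\begin{lemma}\label{lemma_finite}
There is a flow invariant family of finite dimensional spaces $\cF(z)$ of smooth sections of $\cE$ over $W^u(z)$ with the following properties. It depends only on the leaf and is continuous in $z$ in the local $C^\infty$ topology. For periodic $p$, the space $\cF(p)$ contains $\hat P$ whenever $P$ has the current type, degree at most $D$ and weights less than $4D$.
\end{lemma}

\begin{lemma}\label{lemma_parallel}
Let $\Sigma\ne0$ be a continuous invariant subbundle of $(S^rE^u)^*$, $r\ge1$, over an open dense invariant set $\Omega$. Assume that for every periodic $p\in\Omega$ the fibers of $\Sigma$ over $B_n\subset W^u(p)$ and $B_n'\subset W^s(p)$ are, in parallel frames, within $\mu^{-n+o(n)}$ of $\Sigma(p)$. Then either $\Sigma=(S^rE^u)^*$ or $E^s$ is $C^\infty$.
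\end{lemma}

\subsection{Relations and their subbundles}

A {\it relation} is a section $\lambda\in\cF(z)$ which vanishes on the stable jet at every point of $W^u(z)$. Denote the space of relations by $\cV(z)$. Its dimension is upper semicontinuous and constant along the minimal foliation $W^{0u}$. Hence the dimension is constant and $\cV$ is a continuous bundle.

Let $d\lambda(z)$ be the differential of $\lambda(z)$ in the active variables at the stable jet. It is a linear form in the jet at $z$ of a variation $F$ defined on $W^s(z)$. For type I, $F$ is the variation of $S$, which is intrinsically a function with $F(z)=0$ and $dF(z)=0$. For type II, $F$ is a density vanishing at $z$. We say that $d\lambda(z)$ has {\it order} at most $m$ if it involves only the first $m$ active blocks. Equivalently, it involves only the $r$-jet of $F$, where $r=m+1$ for type I and $r=m$ for type II.

Given $m\ge1$, take $D=2m+2$ and let $\cR_m(z)$ be the space of all $d\lambda(z)$ of order at most $m$. The map $\lambda\mapsto d\lambda(z)$ and its part of order greater than $m$ both have maximal rank on an open invariant set $\Omega_m$, which is dense by transitivity. Over $\Omega_m$ the spaces $\cR_m$ form a continuous invariant bundle.

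\begin{claim}\label{claim_periodic}
For periodic $p$, the space $\cR_m(p)$ consists of the linear forms in the first $m$ active blocks which are congruent modulo $I(p)$ to a combination of inert monomials. It contains every $d\lambda(p)$ of order at most $m$, whichever $D$ is used to define the relation $\lambda$.
\end{claim}

\begin{proof}
By Lemma~\ref{lemma_exp}(2), all homogeneous parts of the Taylor series of a relation lie in $I(p)$. So $d\lambda(p)$ satisfies such a congruence. Conversely, in such a congruence we can discard all weights $\ge2m+2$. We are left with $P\in I(p)$ of degree less than $2m+2$, and $\hat P$ is the required relation.
\end{proof}

Assume that the proposition fails at $p_0$, and choose a non-zero homogeneous $P\in I(p_0)$ of the current type and of least weight. It involves an active variable. For type I this is because a non-zero polynomial in $x$ is not flat, and for type II it follows from the first run. The corresponding partial derivative of $P$ is not in $I(p_0)$, by minimality.

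Thus, for large $D$, $\hat P$ is a relation whose differential does not vanish identically. By continuity of $\cV$, relations with non-zero differential exist at all points of an open set. By the claim, $\cR_D\neq0$ over $\Omega_D$.

Let $m$ be the least integer with $\cR_m\neq0$ over $\Omega_m$. By minimality and the claim, taking the top order part $\cR_m\to(S^rE^u)^*$ is injective at periodic points of $\Omega_1\cap\dots\cap\Omega_m$. So it is injective over an open dense invariant subset $\Omega$ of this intersection. Denote its image by $\Sigma$.

\begin{claim}\label{claim_full}
$\Sigma=(S^rE^u)^*$.
\end{claim}

\begin{proof}
We verify the assumption of Lemma~\ref{lemma_parallel}. Let $p\in\Omega$ be periodic.

First fix a basis of $\cV(p)$. The differentials of its elements at $(x,0)$ are smooth functions of $x$ and of the $s$-blocks of $J(x)$. This is true for both types, since type II relations are affine in $\rho$. The two ranks which define $\cR_m$ are constant near $p$, so Cramer's rule shows that
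\begin{equation}\label{eq_u}
\cR_m(x,0)\text{ is a smooth function of }\big(x,s_x^{(1)},\dots,s_x^{(D)}\big).
\end{equation}
Lemma~\ref{lemma_exp}(1) now gives the estimate on $B_n$.

Next let $z=(0,y)$, $y\in B'_n$, and use the adapted chart $(\xi,\eta-u_y(\xi))$. On $W^s(p)$ this chart differs from the original one by a translation, so its frame is parallel. A unit element of $\cR_m(z)$ equals $d\lambda(z)$ for a relation $\lambda$ which is bounded independently of $y$.

For $x\in B_n$ the relation $\lambda$ vanishes on the jet of the stable leaf of $x$ at its intersection with $W^u_{loc}(z)$. By truncation this jet, with its base point, equals $\Pi(J(x),J'(y))+O(\mu^{-kn})$. Here $\Pi$ is smooth and $\Pi(\cdot,0)$ simply forgets the higher blocks. For type II we regard $\lambda$ as a linear form in the unnormalized density, on which $\Pi$ acts linearly.

Let $P$ be the part with weights $\le k$ of the Taylor series of $\lambda\circ\Pi(\cdot,J'(y))$. It has the current type and bounded coefficients, and $P\circ J=O(\mu^{-kn})$ on $B_n$. The entries of $J'(y)$ are at most $\mu^{-n+o(n)}$. So, for large $k$, the active linear part of $P$ is within $\mu^{-n+o(n)}$ of $d\lambda(z)$.

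Let $\delta$ be a functional on $\cP$ which vanishes on $I(p)$, on the inert monomials and on all weights $\ge2m+2$. Its values on the first $m$ active blocks form a vector $t_\delta$. By Claim~\ref{claim_periodic}, these vectors fill out the annihilator of $\cR_m(p)$. Applying \eqref{eq_test} to $P$ gives $|d\lambda(z)t_\delta|\le\mu^{-n+o(n)}$. Since $\cR_m(z)$ and $\cR_m(p)$ have the same dimension, they are within $\mu^{-n+o(n)}$ of each other. The same then holds for $\Sigma$.
\end{proof}

We now obtain a contradiction in each of three cases. Fix a periodic point $p\in\Omega$ and write $V=s^{(1)}$ and $U=u^{(1)}$.

\subsection{Case I: relations of order $m\ge2$}
Consider variations $F=F_{r-1}+F_r+\dots$, written in a coordinate on $W^s(z)$ as sums of homogeneous terms. By Claim~\ref{claim_full}, the equations $\cR_m(z)$ on such variations read $F_r=LF_{r-1}$ for a linear map $L$.

Let $\hat\eta=\eta+Q(\eta)+\dots$, with $Q$ quadratic, be the affine coordinate on the leaf. Denote by $L$ and $\hat L$ the maps computed in the coordinates $\eta$ and $\hat\eta$. Then $L=\hat L+\iota(Q)$, where $\iota(Q)F=Q\cdot\nabla F$ for type I and $\iota(Q)F=\dv(FQ)$ for type II.

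The map $\iota$ is injective, as we see by testing it on powers of linear forms. For type I this is immediate. For type II, $\iota(Q)=0$ gives $(r-1)Q=-(\dv Q)\eta$, and taking the divergence gives $(r+d)\dv Q=0$. By complete reducibility, $\iota$ has a $GL(d,\R)$-equivariant left inverse $\pi$.

Now $\pi\hat L$ is a continuous invariant section of $S^2E^u\otimes(E^u)^*$ over $\Omega$. At a periodic point all eigenvalues of the return map on this space have modulus at least $\mu^{2-a}>1$. So $\pi\hat L$ vanishes at periodic points, and hence everywhere. Thus $Q=\pi L$.

By \eqref{eq_parallel}, $\partial_{x_i}s_x(\eta)\cdot d\eta=d\hat\eta_i$. Integrating in $x$ and comparing the terms linear in $\eta$ gives $\partial_{x_i}V=D^2Q_i$. Therefore, by \eqref{eq_u}, $\partial_xV$ is a smooth function of $x$ and the $s$-blocks near $p$. These blocks have weights at least $2$. So on $B_n$ the derivative $\partial_xV$ is within $\mu^{-2n+o(n)}$ of a fixed affine function of $x$. Integrating along rays, $V$ is within $\mu^{-3n+o(n)}$ of a fixed polynomial.

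The variable $V_{11}$ has weight $2$, so by Lemma~\ref{lemma_exp}(2) it is congruent to a polynomial in $x$ modulo $I(p)$. For type I this contradicts $\cR_1(p)=0$. For type II it contradicts the result of the first run.

\subsection{Case II: type I relations of order one}
By Claims~\ref{claim_periodic} and~\ref{claim_full}, each $V_{ij}$ is congruent to a combination of inert monomials of the same weight, which is less than $4$. Such a monomial is either a monomial in $x$, or the product of some $x_k$ with an entry of $V$ of smaller weight. By induction on the weight there are polynomials $P_{ij}=V_{ij}-c_{ij}(x)$ in $I(p)$.

Take $D=1$. The map $f^{-1}$ sends $V$ to $A^{-1}V(A^{-1})^{\mathsf T}$ plus a function of $x$. So the relation $\hat P_{ij}$ is $V_{ij}$ plus a function of $x$, and its linear part is parallel.

For $z\in M$ consider the space of relations in $\cV(z)$ with parallel linear part. Taking the linear part embeds it into $(S^2E^u(z))^*$. Its dimension is upper semicontinuous and constant along $W^{0u}$, hence constant, and at $p$ it is maximal. Solving these relations for $V$ shows that $E^s$ is uniformly smooth along $W^u$. It is always uniformly smooth along $W^{0s}$. By (F3) it is smooth, a contradiction.

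\subsection{Case III: type II relations of order one}
Now each entry of $\rho^{(1)}$ is congruent to a combination of inert monomials of weight less than $2$, that is, to a linear function of $x$. This gives $d$ relations at $p$ with $D=1$ and independent differentials. By continuity of $\cV$, on every nearby local unstable leaf $\rho^{(1)}$ is a uniformly smooth function of the base point and of $V$.

In the chart $(\xi,\eta-u_y(\xi))$ the density of the stable leaf is $\rho_x/\det(I-Du_yDs_x)$. Taking the logarithmic derivative, we find that at the intersection point $(\xi,\eta)$
\begin{equation}\label{eq_rho}
\partial_1\log\rho_x+\tr\big((I-Du_yDs_x)^{-1}Du_y\,\partial_1Ds_x\big)=\Psi_y(\xi,Ds_x).
\end{equation}
Here $\partial_1=\partial/\partial\eta_1$, and $\Psi_y$ is smooth with bounds independent of $y$.

Call a functional $\delta$ on $\cP$ a {\it derivation} if it vanishes on $I(p)$, on constants, on products of two or more variables, and on all large weights. Applying $\delta$ to the Taylor coefficients of $S$ and $\rho$ gives polynomials $F(\eta)$ and $H(\eta)$ which vanish at $0$. Truncate \eqref{eq_rho} and apply \eqref{eq_test}. This amounts to linearizing at $s=0$, $\rho=1$, where the intersection point is $(0,y)$. We obtain, for every $k$ and all $y\in B_n'$,
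\begin{equation}\label{eq_lin}
\partial_1H(y)+\tr\big(U(y)\,\partial_1D^2F(y)\big)=D\Psi_y(0,0)\big(\nabla F(y),D^2F(y)\big)+O(\mu^{-kn}).
\end{equation}

If $F=0$ then the polynomial $\partial_1H$ is flat, hence zero. The same argument applies to the other partial derivatives, so $H=0$. By duality, every $\rho$-variable is congruent modulo $I(p)$ to a combination of $x$, the $s$-variables and products of variables. By induction on the weight, the type I polynomials map onto $\cP/I(p)$. By the first run this map is also injective.

Hence every polynomial $F$ with $F(0)=0$ comes from a unique derivation, and $H=H_F$ depends linearly on $F$. In particular, \eqref{eq_lin} holds uniformly for $F$ in a bounded set of cubic polynomials. Take $F_y(\eta)=\frac16\big((\eta_1-y_1)^3+y_1^3\big)$. Then
$$
U_{11}(y)=-(\partial_1H_{F_y})(y)+O(\mu^{-kn})\quad\text{on }B_n'\text{, for every }k.
$$
The first term on the right is a polynomial in $y$. So $I'(p)$ contains a non-zero polynomial of type I, contrary to the first run. This proves Proposition~\ref{prop_indep}, up to the two lemmas.

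\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lemma_finite}]
Put $C_0=4aD$. Say that a section $\lambda$ over $W^u(z)$ is {\it tempered} if, for every $j$, the $C^j$ norm of $\phi^{-t}_*\lambda$ on the unit ball about $\phi^{-t}z$ is $O(e^{C_0t})$ as $t\to\infty$. The sections $\hat P$ in the statement are tempered, because $\phi_*^{-n\ell}\hat P=\widehat{T_0^{-n}P}$ and $\mu\le e^{a\ell}$. We construct a family which contains all tempered sections, by induction on the length of the filtration from Section~\ref{sec_jets}.

Let $\cE_1\subset\cE$ be the first term of the filtration and let $\bar\cF$ be the family for $\cE/\cE_1$. By compactness the norm of $\phi^{-t}_*$ on $\bar\cF$ is $O(e^{C_2t})$ for some $C_2\ge C_0$. Since $\cE_1$ is a tensor bundle, its sections $c$ satisfy
\begin{equation}\label{eq_contract}
|\nabla^j\phi^t_*c|\le C(j)\,e^{(C_1-j)t}\,|\nabla^jc|\circ\phi^{-t},
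\end{equation}
where $\nabla$ is the affine derivative along $W^u$ and $C_1$ does not depend on $j$.

Fix an integer $k>C_1+C_2$ and a splitting $\varsigma\colon\cE/\cE_1\to\cE$ which is uniformly smooth along $W^u$. For $\bar\lambda\in\bar\cF(z)$ put $\lambda_t=\phi^t_*\varsigma\phi^{-t}_*\bar\lambda$. Let $\cF(z)$ consist of the smooth sections $\lambda$ whose projection $\bar\lambda$ lies in $\bar\cF(z)$ and for which $\nabla^{k+1}(\lambda-\lambda_t)\to0$ locally uniformly as $t\to\infty$. This family is flow invariant and depends only on the leaf. By \eqref{eq_contract} it contains the tempered sections.

The kernel of $\cF(z)\to\bar\cF(z)$ consists of the polynomial sections of $\cE_1$ of degree at most $k$. By \eqref{eq_contract}, for $j>k$ and $|t'-t|\le1$, the derivative $\nabla^j(\lambda_{t'}-\lambda_t)$ decays exponentially in $t$ on compact sets. Subtract from each term of the series $\sum_{n\ge0}(\lambda_{n+1}-\lambda_n)$ its Taylor polynomial of degree $k$ at $z$. The resulting series converges in the local $C^\infty$ topology, uniformly for bounded $\bar\lambda$. Adding $\lambda_0$ gives a lift of $\bar\lambda$ to $\cF(z)$ which is linear in $\bar\lambda$ and continuous in $z$. Hence $\cF$ is finite dimensional and continuous.
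\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma_parallel}]
Assume that $\Sigma$ is a proper subbundle. Then $d\ge2$.

\smallskip
{\it Step 1: holonomy invariance.} Each fiber of $\Sigma$ determines a $GL(d,\R)$-orbit in a Grassmannian, and these orbits are locally closed submanifolds. Let $O$ be the orbit which occurs along a dense trajectory of the flow. All fibers lie in $\overline O$, so those lying in $O$ form a non-empty open subset of $\Omega$. Choose a periodic point $p$ in this subset.

For $x\in W^u(p)$ and large $n$ we can write $\Sigma(A^{-n}x)=g_n\Sigma(p)$ with $|g_n-I|\le\mu^{-n+o(n)}$. By invariance $\Sigma(x)=A^ng_nA^{-n}\Sigma(p)$, while $|A^ng_nA^{-n}-I|\le\mu^{(a-2)n+o(n)}\to0$. Thus $\Sigma$ is parallel along $W^u(p)$. In the same way it is parallel along $W^s(p)$.

Let $h$ be a weak stable holonomy between unstable leaves contained in $W^{0u}(p)$. By Lemma~\ref{lemma_hol}, $Dh$ preserves $\Sigma$ at the points of $W^{0s}(p)$. These points are dense in the domain of $h$, so $Dh$ preserves $\Sigma$ everywhere. In suitable affine coordinates, $Dh$ therefore takes values in the stabilizer $\mathbf G\subset GL(d,\R)$ of the subspace $R=\Sigma(p)^\perp$, where $0\ne R\ne S^r\R^d$. Let $\mathbf G^0$ be the identity component and $\mathfrak g$ the Lie algebra of $\mathbf G$.

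\smallskip
{\it Step 2: $\mathbf G^0$ is irreducible on $\R^d$.} Take two lifts of $W^u(p)$ with distinct backward endpoints $y,y'$. They give affine coordinates on $\partial X\setminus\{y\}$ and $\partial X\setminus\{y'\}$, which we center at $y'$ and $y$. The transition map is a holonomy $h\colon\R^d\setminus\{0\}\to\R^d\setminus\{0\}$, and $h(x)\to0$ as $x\to\infty$. Its domain is connected, so we can arrange that $Dh\in\mathbf G^0$.

Let $L$ be a non-zero proper invariant subspace. For $x\notin L$ we have $h(x+L)\subset h(x)+L$. Going to infinity in $x+L$ gives $h(x)\in L$. This is impossible because $h$ is open.

\smallskip
{\it Step 3: $\mathfrak g$ has no elements of rank one.} Suppose that $v\otimes\zeta\in\mathfrak g$ is non-zero, and write $v_g\otimes\zeta_g$ for its conjugate by $g\in\mathbf G^0$. By irreducibility and analyticity, $\zeta_g(v)\ne0$ for a dense set of $g$. So $\mathfrak gv$ contains all $v_g$ and equals $\R^d$. Thus the orbit of $v$ is open, and similarly the orbit of $\zeta$ is open.

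View $S^r\R^d$ as polynomials on the dual space, where $v\otimes\zeta$ acts as $v\partial_\zeta$. Then $v^r\partial_\zeta^r=\prod_{j=0}^{r-1}(v\partial_\zeta-j\zeta(v))$ preserves $R$. For $0\ne P\in R$ we get $P(\zeta_g)v_g^r\in R$ for all $g$. Hence $R$ contains the $r$-th powers of an open set of vectors. These span $S^r\R^d$, a contradiction.

\smallskip
{\it Step 4: elliptic regularity.} For a matrix $g$ let $\Xi(g)\colon R\to S^r\R^d/R$ be the induced map. Then $\Xi(Dh)=0$. For $g\in\mathbf G$ the kernel of $D\Xi(g)$ is $g\mathfrak g$, which contains no matrix of rank one.

A difference quotient $u$ of $h$ satisfies $\mathsf B(x)Du=0$, where $\mathsf B(x)$ is the average of $D\Xi$ over a short segment starting at $Dh(x)$. By (F1), $\mathsf B$ is uniformly $C^\vartheta$. So $\dv(\mathsf B^*\mathsf B\,Du)=0$ is a system with $C^\vartheta$ coefficients which satisfies the Legendre--Hadamard condition. For such systems with $C^{j+\vartheta}$ coefficients, the interior Schauder estimates bound the $C^{j+1+\vartheta}$ norm of a solution by its $C^0$ norm~\cite[Chapter 5]{GM}. Thus $h$ is $C^{2+\vartheta}$. Repeating the argument bounds all derivatives of $h$.

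Finally, in a small product box fix an unstable plaque $W_0\subset W^{0u}(p)$. On any other plaque of $W^{0u}(p)$ in the box choose affine coordinates in which the holonomy to $W_0$ has derivative $I$ at the center. The bounds above are then uniform. Since these plaques are dense, the bounds hold for all unstable plaques. So the projection to $W_0$ along $W^{0s}$ is uniformly smooth along $W^u$ and constant along $W^{0s}$. By (F3) it is a smooth submersion. The kernel of its differential meets the contact distribution in $E^s$, which is therefore smooth.
\end{proof}

\begin{thebibliography}{DLVY}

\bibitem[A1]{An} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary. Ann. of Math. 125 (1987).

\bibitem[A2]{An2} A. Ancona, Th\'eorie du potentiel sur les graphes et les vari\'et\'es. Lecture Notes in Math. 1427, Springer, 1990.

\bibitem[AS]{AS} M. Anderson, R. Schoen, Positive harmonic functions on complete manifolds of negative curvature. Ann. of Math. 121 (1985).

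\bibitem[BFL]{BFL} Y. Benoist, P. Foulon, F. Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables. J. Amer. Math. Soc. 5 (1992).

\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. Geom. Funct. Anal. 5 (1995).

\bibitem[CM]{CM} T. Colding, W. Minicozzi, Weyl type bounds for harmonic functions. Invent. Math. 131 (1998).

\bibitem[DLVY]{DLVY} J. De Simoi, M. Leguil, K. Vinhage, Y. Yang, Entropy rigidity for 3D conservative Anosov flows and dispersing billiards. Geom. Funct. Anal. 30 (2020).

\bibitem[FL]{FL} P. Foulon, F. Labourie, Sur les vari\'et\'es compactes asymptotiquement harmoniques. Invent. Math. 109 (1992).

\bibitem[Gh]{Gh} \'E. Ghys, Flots d'Anosov dont les feuilletages stables sont diff\'erentiables. Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[GM]{GM} M. Giaquinta, L. Martinazzi, An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs. 2nd ed., Edizioni della Normale, 2012.

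\bibitem[Go]{Go} A. Gogolev, Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov flows and the Foulon conjecture. arXiv:2610.31823.

\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz, Smooth rigidity for codimension one Anosov flows. arXiv:2112.01595.

\bibitem[Gd]{Good} I. J. Good, Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes. Proc. Cambridge Philos. Soc. 56 (1960).

\bibitem[Gou]{Gou} S. Gou\"ezel, Martin boundary of random walks with unbounded jumps in hyperbolic groups. Ann. Probab. 43 (2015).

\bibitem[Ha]{Ha} B. Hasselblatt, Regularity of the Anosov splitting and of horospheric foliations. Ergodic Theory Dynam. Systems 14 (1994).

\bibitem[Hu]{Hu} T. Humbert, Katok's entropy conjecture near real and complex hyperbolic metrics. Duke Math. J. 175 (2026).

\bibitem[J]{J} J.-L. Journ\'e, A regularity lemma for functions of several variables. Rev. Mat. Iberoamericana 4 (1988).

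\bibitem[KLP]{KLP} V. Kaimanovich, V. Le Prince, Matrix random products with singular harmonic measure. Geom. Dedicata 150 (2011).

\bibitem[Kal]{Kal} B. Kalinin, Non-stationary normal forms for contracting extensions. arXiv:2006.12662.

\bibitem[Kan]{Kan} M. Kanai, Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations. Ergodic Theory Dynam. Systems 8 (1988).

\bibitem[Kat]{Kat} A. Katok, Four applications of conformal equivalence to geometry and dynamics. Ergodic Theory Dynam. Systems 8$^*$ (1988).

\bibitem[KT]{KT} P. Kosenko, G. Tiozzo, The fundamental inequality for cocompact Fuchsian groups. Forum Math. Sigma 10 (2022).

\bibitem[L]{L} F. Ledrappier, Harmonic measures and Bowen--Margulis measures. Israel J. Math. 71 (1990).

\bibitem[LS]{LS} F. Ledrappier, L. Shu, Entropies for negatively curved manifolds. arXiv:1905.02747.

\bibitem[Li]{Li} P. Li, Harmonic sections of polynomial growth. Math. Res. Lett. 4 (1997).

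\bibitem[OAI]{OAI} OpenAI, Entropy equality and local symmetry in negative curvature. Preprint, September 2026, github.com/openai/math.

\bibitem[Ot]{Ot} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative. Rev. Mat. Iberoamericana 8 (1992).

\bibitem[Su]{Su} D. Sullivan, The Dirichlet problem at infinity for a negatively curved manifold. J. Differential Geom. 18 (1983).

\bibitem[Y]{Y} C. Yue, Brownian motion on Anosov foliations and manifolds of negative curvature. J. Differential Geom. 41 (1995).

\end{thebibliography}

\end{document}
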